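# Entire minimal graphs over $\mathbb R^8$ form a finite-dimensional set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the set of all entire solutions of the minimal surface equation in eight variables, the first dimension in which Bernstein's theorem fails, is finite-dimensional. No assumption is made on the growth of the solutions or on their tangent cones at infinity. In particular, a fixed finite list of linear measurements on the unit ball distinguishes any two entire solutions.

## 1. Introduction

Every solution $u:\mathbb R^n\to\mathbb R$ of the minimal surface equation
$$
\operatorname{div}\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=0 \tag{1}
$$
is affine when $n\le7$, by theorems of Bernstein, De Giorgi, Almgren and Simons (see Giusti, 1984). Bombieri, De Giorgi & Giusti (1969) found a non-affine solution for $n=8$. Simon (1989) constructed many more examples, and studied the asymptotics of solutions under hypotheses on their tangent cones at infinity. The problem of describing all entire solutions remains open (for a survey see Mooney, 2024).

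A basic question is whether they depend on finitely many parameters. The linear model is the theorem of Colding & Minicozzi (1997) on harmonic functions of polynomial growth. For minimal hypersurfaces there are rigidity theorems near particular cones (Simon & Solomon, 1986; Edelen & Spolaor, 2023; Edelen & Székelyhidi, 2024), and finiteness theorems when all singularities are isolated (Edelen, 2024). The tangent cones at infinity of a non-affine graph, however, are singular along a whole line, and their cross-sections have not been classified even for $n=8$. We know of no earlier bound on the dimension of the set of entire solutions for any $n\ge8$.

Here we prove that this set is finite-dimensional when $n=8$ (Theorem 2.8 and Corollary 3.1). We work with the upper box-counting dimension
$$
\dim_B(K)=\limsup_{\epsilon\to0}\frac{\log N(K,\epsilon)}{-\log\epsilon},
$$
where $N(K,\epsilon)$ is the least number of sets of diameter at most $\epsilon$ that cover $K$. A bound on $\dim_B$ controls the topological dimension, and also yields injective linear maps into a Euclidean space.

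We estimate this dimension by iterating a single covering step. The technique is due to Mallet-Paret (1976) and Mañé (1981), who applied it to negatively invariant sets; see also Carvalho, Langa & Robinson (2010, Lemma 1.1). In the version that we need, the iteration runs from large spatial scales to small ones.

**Lemma 1.1.** *Suppose that certain subsets of a set $\mathcal X$ are designated $(s,r)$-thin, and that there are $\theta,r_0>0$ and integers $N_0,N_1$ such that, for every $s>0$:*

*(i) $\mathcal X$ is a union of $N_0$ sets that are $(s,r_0)$-thin;*

*(ii) for $r\le r_0$, every $(s,r)$-thin set is a union of $N_1$ sets that are $(\theta s,r/2)$-thin.*

*Let $\mathcal Y\subset\mathcal X$ carry a metric. If, for some $s$ and $C$ and all small $r$, every $(s,r)$-thin set meets $\mathcal Y$ in a set of diameter at most $Cr$, then $\dim_B(\mathcal Y)\le\log_2N_1$.*

*Proof.* Apply (i) at scale $\theta^{-k}s$, and then apply (ii) $k$ times. This gives $N(\mathcal Y,C2^{-k}r_0)\le N_0N_1^k$ for all large $k$. ∎

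The work lies in proving (ii). We will call a family of graphs thin if each member has a nearby area-minimising barrier that lies above the whole family. Where the curvature is bounded, elliptic estimates divide such a family into boundedly many classes whose members are much closer together. This gives no direct information near the singular lines that appear in limits.

To deal with these lines, we show that the region between a graph and its barrier can be cut across them at a negligible cost in area. This requires the distance between the two to grow more slowly than the inverse cube of the distance to the line. In $\mathbb R^8$, Simons' eigenvalue inequality gives this for every cone except the quadratic ones, and for those we can use the rigidity theorems above.

Section 2 contains the proof, apart from the quadratic case, which is in the appendix. Section 3 gives two consequences.

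## 2. Coverings of families of minimal graphs

### 2.1. Minimising sets

We write $X=(x,z)\in\mathbb R^8\times\mathbb R$ and $e=(0,1)$. Open balls in $\mathbb R^9$ are denoted by $B_s(X)$, with $B_s=B_s(0)$, and $B^8_s$ is the corresponding ball in $\mathbb R^8$.

A *minimiser* in an open set is a set that minimises the perimeter $P$ under compactly supported changes. We use the open representative whose boundary is the support of the perimeter measure. On the regular part $\operatorname{reg}\partial E$, the outer normal is $\nu$ and the second fundamental form is $\mathrm{II}$. A *Jacobi field* is a solution of $Lv=0$, where $L=\Delta+|\mathrm{II}|^2$.

We use the following known results.

**(M1)** (See Giusti, 1984.) Minimisers are compact in $L^1_{\rm loc}$. Along a convergent sequence the sets, their complements and their boundaries converge locally in the Hausdorff sense. Near regular points of the limit, the boundaries converge smoothly as single graphs. Blow-ups and blow-downs are cones, and a boundary point is regular if a tangent cone there, or its complement, lies in a half-space. Regular points are dense and of full measure in the boundary.

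**(M2)** (Bombieri & Giusti, 1972; for this form see Simon, 1987.) There is a $\kappa\ge2$ with the following property. If $E$ minimises in $B_{\kappa s}(X)$, $X\in\partial E$, and $w\ge0$ is smooth and superharmonic on $\operatorname{reg}\partial E\cap B_{\kappa s}(X)$, then
$$
\int_{\operatorname{reg}\partial E\cap B_s(X)}w\le Cs^8\inf_{\operatorname{reg}\partial E\cap B_s(X)}w .
$$
In particular, $\operatorname{reg}\partial E\cap B_s(X)$ lies in a single component of $\operatorname{reg}\partial E\cap B_{\kappa s}(X)$. For a minimiser in the whole space, $\operatorname{reg}\partial E$ is connected.

**(M3)** (Simon, 1987.) If $E\subset F$ are minimisers in the whole space and their boundaries meet, then $E=F$.

**(M4)** The singular points of a minimiser $\Gamma\subset\mathbb R^8$ are isolated. At each of them the tangent cone is unique and has a smooth connected link $\Sigma$. Near the point, $\partial\Gamma$ is the graph over this cone of a function $\phi$ with $r^{k-1}|\nabla^k\phi|\to0$ as $r\to0$, for each $k\geq0$ (Simon, 1983). The largest eigenvalue $\mu$ of $\Delta_\Sigma+|\mathrm{II}_\Sigma|^2$ is at least $6$ (Simons, 1968). Equality holds only when $\Sigma$ is a product of two round spheres (Wu, 1993; Perdomo, 2002), in which case the cone is called *quadratic*.

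Let $\mathcal G$ be the class of minimisers $E$ in $\mathbb R^9$ such that $E\subset E+te$ for all $t>0$, and put
$$
\mathcal G_0=\{E\in\mathcal G:0\in\partial E\}.
$$
Both classes are compact and invariant under dilations. The class $\mathcal G$ is also invariant under translations, and contains the subgraph of every entire solution of (1).

For $E\in\mathcal G$, the function $\nu\cdot e$ is a non-negative Jacobi field, and so is superharmonic. By (M2) it either vanishes identically or is locally bounded away from zero. In the first case $E$ is a *cylinder* $\Gamma\times\mathbb R$, with $\Gamma$ a minimiser in $\mathbb R^8$. In the second, $\partial E$ is locally a Lipschitz graph, and hence smooth. Thus *the singular set of $\partial E$ is a locally finite union of vertical lines, and is empty unless $E$ is a cylinder.*

Following Cheeger & Naber (2013), define the regularity scale at $X\in\mathbb R^9$ by
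$$
\ell(X)=\ell_E(X)=\sup\{\rho>0:\ \partial E\cap B_\rho(X)\text{ is smooth with }|\mathrm{II}|\le1/\rho\},
$$
with $\ell=0$ on the singular set. It is $1$-Lipschitz, unless $\partial E$ is flat and $\ell\equiv\infty$, and it is jointly continuous in $(E,X)$. By compactness there is a $c_0\in(0,1)$ such that every ball $B_s(X)$ with $X\in\partial E$ contains a point $Y\in\partial E$ with $\ell(Y)\ge c_0s$.

### 2.2. The gap between ordered minimisers

Fix $R=4\kappa$. A pair $(E,G)$ is *admissible at* $(X,s)$ if $E\in\mathcal G$, $X\in\partial E$, and $G\subsetneq\mathbb R^9$ is an open set that is a minimiser in $B_{Rs}(X)$ and contains $E\cap B_{Rs}(X)$. For such a pair we set
$$
h(Y)=\operatorname{dist}(Y,\mathbb R^9\setminus G),\qquad
g(X,s)=\max\{h(Y):\ Y\in\partial E\cap\overline B_s(X),\ \ell(Y)\ge c_0s\}.
$$
Thus $g$ measures the gap between the two sets at points of controlled curvature only. The argument in the next lemma is that of Simon (1987).

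**Lemma 2.1.** *Let $(E_j,G_j)$ be admissible at $(0,1)$, with $E_j\to E$. Let $Y_j\in\partial E_j\cap\overline B_1$ satisfy $\inf_j\ell_j(Y_j)>0$ and $a_j:=h_j(Y_j)\to0$. Then $G_j\to E$ in $B_4$. If all $a_j>0$, then along a subsequence:*

*(i) there is a positive Jacobi field $v$ on $\operatorname{reg}\partial E\cap B_4$ such that $h_j(Z_j)/a_j\to v(Z)$ whenever $\partial E_j\ni Z_j\to Z\in\operatorname{reg}\partial E\cap B_4$;*

*(ii) for each compact $K\subset B_4\setminus\operatorname{sing}\partial E$ and all large $j$, we have $\operatorname{dist}(\cdot,E_j)\le C_Ka_j$ on $G_j\cap K$.*

*Proof.* Pass to any subsequence along which $G_j\to G$ in $B_R$ and $Y_j\to Y$. Then $E\cap B_R\subset G$ and $Y\in\operatorname{reg}\partial E\cap\partial G$.

If one of $\partial E$, $\partial G$ is regular at a common point, then so is the other, by (M1), and they agree nearby by the strong maximum principle. Hence the component $U$ of $\operatorname{reg}\partial E\cap B_R$ through $Y$ is also a component of $\operatorname{reg}\partial G\cap B_R$. By (M2), $U$ contains $\operatorname{reg}\partial E\cap B_4$. It follows that $0\in\partial G$, and by (M2) again $U$ contains $\operatorname{reg}\partial G\cap B_4$. So $G=E$ in $B_4$.

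Over compact subsets of $U$, both $\partial E_j$ and $\partial G_j$ are normal graphs that tend smoothly to zero. The difference of their heights is non-negative and equals $(1+o(1))h_j$. It solves a linear elliptic equation whose coefficients converge to those of $L$. Since $U$ is connected, the Harnack inequality and Schauder estimates give (i) and (ii). ∎

Taking a constant sequence shows that $g(0,1)=0$ forces $G=E$ in $B_4$. We also obtain a rough polynomial bound on the gap.

**Lemma 2.2.** *There are constants $C$ and $N\geq1$ such that, if $(E,G)$ is admissible at $(0,1)$, $Y\in\partial E\cap B_3$, and $\tau:=\max\{\ell(Y),h(Y)\}>0$, then*
$$
h(Y)\le C\min\{\tau,1\}^{-N}g(0,1).
$$

*Proof.* First, $g(X,s)\le Cg(0,1)$ for $X\in\partial E\cap\overline B_3$ and $\frac14\le s\le\frac12$. Indeed, $h$ is $1$-Lipschitz, so $g(X,s)\le g(0,1)+5$. Any sequence of counterexamples would therefore have $g_j(0,1)\to0$, and would contradict Lemma 2.1. Rescaling and iterating gives
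$$
g(Y,s)\le Cs^{-N}g(0,1)\qquad\text{for }0<s\le\tfrac12 .
$$

Next, $h(0)\ge1$ implies $g(0,1)\ge c>0$, because $g_j(0,1)\to0$ implies $h_j(0)\to0$ by Lemma 2.1.

Now let $s=\min\{\tau,\frac12\}$. If $\ell(Y)\ge s$ then $h(Y)\le g(Y,s)$ by definition. Otherwise $h(Y)\ge s$, so that $g(Y,s)\ge cs$ and $h(Y)\le g(Y,s)+s\le Cg(Y,s)$. ∎

### 2.3. Growth near the singular lines

A *degenerating sequence* is a sequence of pairs $(E_j,G_j)$, admissible at $(0,1)$, such that $E_j\to E$, $0<g_j:=g_j(0,1)\to0$, and the conclusions of Lemma 2.1 hold with $a_j=g_j$. For its limiting Jacobi field $v$ put
$$
\bar v(X,s)=\max\{v(Y):\ Y\in\partial E\cap\overline B_s(X),\ \ell(Y)\ge c_0s\}.
$$
The following lemma is proved in the appendix.

**Lemma 2.3.** *Suppose that a degenerating sequence has limit $E=\Gamma\times\mathbb R$, and that $\Gamma$ has a quadratic tangent cone at $p$. Then every point of $(\{p\}\times\mathbb R)\cap\overline B_1$, with at most one exception, has a neighbourhood in which $v\,\ell^{5/2}$ is bounded.*

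We combine it with a linear estimate that is valid for every cone.

**Proposition 2.4.** *For every degenerating sequence and every $\eta>0$, the set $\operatorname{sing}\partial E\cap\overline B_1$ is covered by finitely many balls $B_{s_i}(X_i)$, centred on it, such that*
$$
s_i\le\tfrac14,\qquad\sum_is_i^3\le\tfrac12,\qquad\sum_is_i^{5/2}\,\bar v(X_i,s_i)^{1/2}<\eta. \tag{2}
$$

*Proof.* We may assume that $E=\Gamma\times\mathbb R$. The set in question is a finite union of segments $J=(\{p\}\times\mathbb R)\cap\overline B_1$, and it suffices to make both sums arbitrarily small for one of them.

For $x\in\operatorname{reg}\partial\Gamma$ near $p$, define
$$
w(x)=\int_{-2}^2v(x,z)\cos(\pi z/4)\,dz .
$$
Integrating by parts twice, and using $v>0$ in the boundary terms, gives $L_\Gamma w\le(\pi/4)^2w$, where $L_\Gamma$ is the Jacobi operator of $\partial\Gamma$.

Using (M4), regard $w$ as a function on the tangent cone, with polar coordinates $(r,\omega)$. The Harnack inequality and interior estimates for $v$ give $|\nabla^kw|\le Cr^{-k}w$ for $k=1,2$. Therefore
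$$
w_{rr}+\frac6r\,w_r+\frac1{r^2}\big(\Delta_\Sigma+|\mathrm{II}_\Sigma|^2\big)w\le o(r^{-2})\,w\qquad\text{as }r\to0 .
$$
Let $\psi>0$ be the eigenfunction belonging to $\mu$, and set $f(t)=\int_\Sigma w(\exp t,\omega)\psi(\omega)\,d\omega>0$. Then $y=f'/f$ satisfies
$$
y'\le-(y^2+5y+\mu)+o(1)\qquad\text{as }t\to-\infty .
$$

Choose $\beta>5/2$ with $\beta^2-5\beta+\mu>0$. If $\mu>6$ we can take $\beta<3$, and if $\mu=6$ we take $\beta=7/2$. For $y\le-\beta$ and $t$ sufficiently negative we have $y'\le-c(1+y^2)$, which would send $y$ to $-\infty$ within a bounded time. So $y>-\beta$ for all sufficiently negative $t$, and $f(\log s)\le Cs^{-\beta}$ for small $s$.

Let $X_i=(p,z_i)$ be $s/2$-separated points of $J$. Since $\Sigma$ is connected, the Harnack inequality bounds $\bar v(X_i,s)$ by a constant times any value of $v$ on $\{r=s,\ |z-z_i|\le s\}$. Hence
$$
\sum_i\bar v(X_i,s)\le Cs^{-1}f(\log s)\le Cs^{-1-\beta}. \tag{3}
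$$

Suppose that $\mu>6$, and take a maximal such set of points. It has at most $C/s$ elements, and the balls $B_s(X_i)$ cover $J$. We have $\sum_i s^3\le Cs^2$, while (3) and the Cauchy–Schwarz inequality give
$$
\sum_is^{5/2}\bar v(X_i,s)^{1/2}\le Cs^{(3-\beta)/2}\to0 .
$$

Suppose that $\mu=6$. Cover the exceptional point of Lemma 2.3, if there is one, by a ball of small radius $\delta$. By (3), it contributes at most $C\delta^{5/2-9/4}$ to the last sum in (2). On the rest of $J$, Lemma 2.3 gives $\bar v(X,s)\le C_\delta s^{-5/2}$ for small $s$. A cover of this part by $C/s$ balls of radius $s$ contributes at most $C_\delta s^{1/4}$. Now choose $\delta$ small, and then $s$ small. ∎

We transfer this cover to the sequence. Choose $X_{ij}\in\partial E_j$ with $X_{ij}\to X_i$. By the continuity of $\ell$ and Lemma 2.1(i), there is a $\sigma>0$ such that, for all large $j$,
$$
\overline B_1\cap\{\ell_j\le\sigma\}\subset\bigcup_iB_{s_i}(X_{ij}),\qquad
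\sum_is_i^{5/2}g_j(X_{ij},s_i)^{1/2}\le\eta\,g_j^{1/2}. \tag{4}
$$

### 2.4. The cost of cutting the gap

Fix $E\in\mathcal G$. If $A\supset E$ has locally finite perimeter and $A\setminus E$ is bounded, let
$$
\mathcal E(A)=P(A;B)-P(E;B)\ge0,
$$
where $B$ is any sufficiently large ball. Since $P(A\cup A')+P(A\cap A')\le P(A)+P(A')$ and $\mathcal E(A\cap A')\ge0$, we have
$$
\mathcal E(A\cup A')\le\mathcal E(A)+\mathcal E(A').
$$

For open sets $G$, $\Omega$ and a compact set $K\subset\Omega$, let $\operatorname{cap}(G,K;\Omega)$ be the infimum of $\mathcal E(A)$ over those $A$ for which $A\setminus E\Subset\Omega$ and $A$ contains the part of $G$ in some neighbourhood of $K$. This quantity is increasing in $G$ and $K$, decreasing in $\Omega$, and subadditive in $K$.

There are two elementary bounds. Taking $A=E\cup B_{2s}(X)$ gives
$$
\operatorname{cap}\big(G,\overline B_s(X);B_{3s}(X)\big)\le Cs^8. \tag{5}
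$$
If $0<\sigma<1$, $K\subset\overline B_1\cap\{\ell\ge\sigma\}$, and $\operatorname{dist}(\cdot,E)\le\delta$ on the part of $G$ near $K$, then
$$
\operatorname{cap}(G,K;B_3)\le C_\sigma\delta^2. \tag{6}
$$
Unless $\delta/\sigma$ is small, (6) follows from (5). If $\delta/\sigma$ is small, move $\partial E$ outwards along its normal by $2\delta\chi$, where $\chi$ is a smooth cutoff equal to $1$ within distance $\sigma/4$ of $K$ and supported within distance $\sigma/2$. The first variation of area vanishes, so the area increases by at most $C_\sigma\delta^2$.

We average over horizontal cuts by setting
$$
I(G,K;\Omega)=\int_{\mathbb R}\operatorname{cap}\big(G,K\cap\{z=t\};\Omega\big)^{1/4}\,dt .
$$
The integrand is upper semicontinuous in $t$, and $I$ is again subadditive in $K$. We abbreviate $I(X,s)=I(G,\overline B_s(X);B_{3s}(X))$. This scales like length cubed, and $I(X,s)\le Cs^3$ by (5).

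**Proposition 2.5.** *(a) If $(E,G)$ is admissible at $(X,s)$ then*
$$
I(X,s)\le Cs^{5/2}g(X,s)^{1/2}.
$$

*(b) For every $\eta>0$ there is a $\sigma>0$ such that every pair that is admissible at $(0,1)$ with $g(0,1)\le\sigma$ satisfies*
$$
I\big(G,\overline B_1\cap\{\ell\le\sigma\};B_3\big)\le\eta\,g(0,1)^{1/2}.
$$

*Proof.* We claim that there is a constant $C_1$ with the following property. Every pair admissible at $(0,1)$ has a finite, possibly empty, collection of points $X_i\in\partial E\cap B_2$ and radii $s_i\le\frac14$ such that, with $g=g(0,1)$,
$$
I(0,1)\le C_1g^{1/2}+\sum_iI(X_i,s_i),\qquad
\sum_is_i^3\le\tfrac12,\qquad
\sum_is_i^{5/2}g(X_i,s_i)^{1/2}\le\tfrac12g^{1/2}.
$$

If not, take a counterexample for each $C_1=j$. The empty collection fails, so $jg_j^{1/2}<I_j(0,1)\le C$. Thus $g_j\to0$. Also $g_j>0$, since $g_j=0$ would give $I_j(0,1)=0$. Pass to a degenerating subsequence, and take the balls in (4) with $\eta=\frac12$. By Lemma 2.1(ii) and (6), the set $\overline B_1\cap\{\ell_j\ge\sigma\}$ contributes at most $Cg_j^{1/2}$ to $I_j(0,1)$, with $C$ independent of $j$. For large $j$ these balls therefore have all the required properties. This contradiction proves the claim.

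The pair is admissible at each $(X_i,s_i)$, so the rescaled claim applies there too. After $k$ generations we obtain
$$
I(0,1)\le C_1g^{1/2}\big(1+\tfrac12+\dots+2^{1-k}\big)+C2^{-k}.
$$
Letting $k\to\infty$ proves (a).

If (b) failed, there would be a degenerating sequence of counterexamples with $\sigma_j\to0$. Use (4) with a small $\eta'$ in place of $\eta$, and apply (a) to each ball. For large $j$ this bounds the left-hand side in (b) by $C\eta'g_j^{1/2}$, which is a contradiction when $C\eta'<\eta$. ∎

### 2.5. Barriers

We now show that a cheap cut around a domain produces a close barrier inside it. Put $\theta=1/(4R)$.

**Lemma 2.6.** *Let $E\in\mathcal G_0$, let $U$ be the union of a family $\mathcal F\subset\mathcal G$, and let $D$ be an open set with $B_{1/4}\subset D\subset B_1$. If*
$$
\operatorname{cap}(U,\partial D;B_3)<\epsilon^2,
$$
*then there is a set $G\supset U\cap B_{1/4}$ such that $(E,G)$ is admissible at $(0,\theta)$ and $g(0,\theta)\le C_2\epsilon$. The constant $C_2$ is absolute.*

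*Proof.* Take a competitor $A_0$ with $\mathcal E(A_0)<\epsilon^2$. Among the sets that agree with $A_0$ outside $D$ and have least perimeter, choose one, $A$, of greatest volume in $D$.

Let $F\in\mathcal F\cup\{E\}$. In a small neighbourhood $\Omega$ of $\overline D$ we have $F\cap(\Omega\setminus D)\subset A$. The minimality of $F$ gives $P(F;\Omega)\le P(F\cap A;\Omega)$, and hence $P(A\cup F;\Omega)\le P(A;\Omega)$. By the choice of $A$, it follows that $F\cap D\subset A$ up to a null set.

Let $G$ be the open representative of $A\cap D$. Then $(E,G)$ is admissible at $(0,\theta)$, $G\supset U\cap D$, and $g(0,\theta)\le1$. Moreover $A\supset E$, $A\setminus E\Subset B_3$, and $\mathcal E(A)<\epsilon^2$. It remains to show that $g(0,\theta)^2\le C\mathcal E(A)$.

Suppose instead that along some sequence $\gamma_j=g_j(0,\theta)>0$ and $\mathcal E(A_j)/\gamma_j^2\to0$. We may assume that $E_j\to E$, and that points at which $\gamma_j$ is attained converge to $Y\in\operatorname{reg}\partial E$. Along a subsequence there is a fixed $\rho>0$ with
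$$
h_j\ge\gamma_j/2\qquad\text{on }\partial E_j\cap B_\rho(Y). \tag{7}
$$
This follows from Lemma 2.1 if $\gamma_j\to0$, and from the Lipschitz continuity of $h_j$ otherwise.

The manifold $\operatorname{reg}\partial E$ is connected and unbounded. Choose a smooth connected domain $W\Subset\operatorname{reg}\partial E$ that contains $Y$ and some points outside $\overline B_4$. Let $\chi\ge0$ be a non-zero smooth function supported in $W\cap B_{\rho/2}(Y)$, and solve
$$
\Delta\varphi=1-M\chi\ \text{ in }W,\qquad\varphi=0\ \text{ on }\partial W .
$$
For large $M$, Hopf's lemma shows that $\varphi>0$ in $W$. Transplant $W$ and $\varphi$ to $\partial E_j$ by normal projection, obtaining $W_j$ and $\varphi_j$. For large $j$ we have $\Delta\varphi_j\ge\frac12$ on $W_j\setminus B_\rho(Y)$.

Near $W_j$, let $d_j$ be the signed distance to $\partial E_j$, positive outside $E_j$, and let $\pi_j$ be the nearest-point projection. Put $\alpha=c\gamma_j$, with $c>0$ small and fixed, and define
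$$
T=\{Z+t\nu(Z):Z\in W_j,\ 0\le t<\alpha\varphi_j(Z)\},\qquad
\xi=\frac{\nabla(d_j-\alpha\varphi_j\circ\pi_j)}{|\nabla(d_j-\alpha\varphi_j\circ\pi_j)|}.
$$
By (7), the set $S=T\setminus A_j$ lies over $W_j\setminus B_\rho(Y)$, up to a null set. It contains $T\setminus B_3$, so $|S|\ge c'\alpha$.

Since $\partial E_j$ is minimal, $\Delta d_j\le0$ on $T$. Also $\nabla d_j\perp\nabla(\varphi_j\circ\pi_j)$. Therefore
$$
\operatorname{div}\xi=\Delta d_j-\alpha(\Delta\varphi_j)\circ\pi_j+O(\alpha^2)\le-\alpha/4\qquad\text{on }S .
$$
We use $\xi$ as a sub-calibration (cf. De Philippis & Paolini, 2009). It has length one, and is the outer normal on the upper boundary of $T$. The divergence theorem on $S$ gives
$$
\mathcal E(A_j\cup T)-\mathcal E(A_j)\le\int_S\operatorname{div}\xi\le-c'\alpha^2/4 .
$$
As $\mathcal E(A_j\cup T)\ge0$, this contradicts $\mathcal E(A_j)/\gamma_j^2\to0$. ∎

### 2.6. Uniform coverings

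We call a family $\mathcal F\subset\mathcal G_0$ *$(s,r)$-thin* if for every $E\in\mathcal F$ there is a set $G$ such that $(E,G)$ is admissible at $(0,s)$,
$$
g(0,s)\le rs,\qquad\text{and}\qquad F\cap B_{Rs}\subset G\ \text{ for all }F\in\mathcal F .
$$

**Proposition 2.7.** *Conditions (i) and (ii) of Lemma 1.1 hold for $\mathcal X=\mathcal G_0$, with $\theta=1/(4R)$.*

*Proof.* By dilation invariance it suffices to check each condition at a single scale.

Suppose that (ii) fails at $s=1$ for every choice of $r_0$ and $N_1$. Then there are $(1,r_j)$-thin families $\mathcal F_j$, with $r_j\to0$, such that $\mathcal F_j$ is not a union of $j$ families that are $(\theta,r_j/2)$-thin.

Choose $E_j\in\mathcal F_j$, and pass to a subsequence along which $E_j\to E$. If $F$ is a subsequential limit of any sets $F_j\in\mathcal F_j$, then thinness and Lemma 2.1 give both $F\subset E$ and $E\subset F$ in $B_4$. So the members of $\mathcal F_j$ converge uniformly to $E$ in $B_4$.

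Choose $\rho\in(\frac14,\frac12)$ such that $\{|x|=\rho\}$ contains no singular line of $\partial E$. Fix a small $\eta>0$, and take $\sigma$ from Proposition 2.5(b). After decreasing $\sigma$, we may assume that $\ell_F>\sigma$ on $\{|x|=\rho\}\cap\overline B_1$ for all $F\in\mathcal F_j$ and all large $j$.

Let $K=\partial E\cap\overline B_2\cap\{\ell_E\ge\sigma/2\}$. Over a fixed neighbourhood of $K$, the boundary of each $F\in\mathcal F_j$ is the normal graph of a function $\phi_F$, and these functions tend smoothly to zero. By Lemma 2.2, $|\phi_F-\phi_{F'}|\le Cr_j$ there for all $F,F'\in\mathcal F_j$. These differences solve linear elliptic equations with uniformly controlled coefficients, so the functions $(\phi_F-\phi_{E_j})/r_j$ are bounded in $C^1$ near $K$.

Given $\epsilon>0$, the Arzelà–Ascoli theorem now divides $\mathcal F_j$ into a number of classes that is bounded independently of $j$, such that within each class
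$$
|\phi_F-\phi_{F'}|\le\epsilon r_j\qquad\text{on }K. \tag{8}
$$

Consider one class, let $U$ be its union, and let $F$ be any member of it. We compute capacities relative to $F$. Since $U\cap B_R$ lies in the barrier provided by thinness, Proposition 2.5(b) gives heights $t^+\in(\frac14,\frac12)$ and $t^-\in(-\frac12,-\frac14)$ with
$$
\operatorname{cap}\big(U,\overline B_1\cap\{\ell_F\le\sigma\}\cap\{z=t^\pm\};B_3\big)\le(5\eta)^4r_j^2 .
$$
By (8) and (6),
$$
\operatorname{cap}\big(U,\overline B_1\cap\{\ell_F\ge\sigma\};B_3\big)\le C_\sigma\epsilon^2r_j^2 .
$$
These three compact sets cover the boundary of $D=\{|x|<\rho,\ t^-<z<t^+\}$. Hence
$$
\operatorname{cap}(U,\partial D;B_3)\le\big(2(5\eta)^4+C_\sigma\epsilon^2\big)r_j^2 .
$$
If first $\eta$ and then $\epsilon$ are chosen small enough, Lemma 2.6 shows that every class is $(\theta,r_j/2)$-thin. This is a contradiction for large $j$. Thus (ii) holds for some $r_0$ and $N_1$.

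For (i), fix $E\in\mathcal G_0$, and cover its singular lines in $\overline B_1$ by finitely many balls for which $\sum s_i^8$ is small. Let $\mathcal N$ be a small neighbourhood of $E$ in $\mathcal G_0$, with union $U$. Apply (5) on these balls and (6) on the rest of $\overline B_1$. This makes $\operatorname{cap}(U,\overline B_1;B_3)$ as small as we please, relative to every member of $\mathcal N$. By Lemma 2.6 we can therefore choose $\mathcal N$ to be $(\theta,r_0)$-thin. Finitely many such neighbourhoods cover the compact set $\mathcal G_0$. ∎

Let $\mathcal S$ be the set of all solutions $u:\mathbb R^8\to\mathbb R$ of (1), and put
$$
\mathcal S_M=\{u\in\mathcal S:\ |u|\le M\text{ on }B^8_2\}.
$$
Solutions are real analytic, so restriction identifies $\mathcal S$ with a subset of $C(\overline B{}^8_1)$.

**Theorem 2.8.** *There is an absolute constant $d_*<\infty$ such that, in the norm of $C(\overline B{}^8_1)$,*
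$$
\dim_B(\mathcal S_M)\le d_*\qquad\text{for every }M>0 .
$$

*Proof.* Let $\mathcal Y=\{u\in\mathcal S_{2M}:u(0)=0\}$, regarded as a subset of $\mathcal G_0$ by taking subgraphs. The interior gradient estimate (Bombieri, De Giorgi & Miranda, 1969) and elliptic regularity give $|\nabla u|+|\nabla^2u|\le C_M$ on $B^8_{3/2}$ for $u\in\mathcal Y$.

Put $s=2M+1$, and suppose that $u,u'\in\mathcal Y$ belong to one $(s,r)$-thin family, with $r$ small. Let $G$ be the barrier associated with $u$. For $|x|\le1$, the point $Y=(x,u(x))$ lies in $\overline B_s$ and has $\ell(Y)\ge c_M>0$. Lemma 2.2, rescaled, gives $h(Y)\le C_Mr$.

So there is a point $(x',z')\notin G$ within distance $C_Mr$ of $Y$. This point is not in the subgraph of $u'$, that is, $u'(x')\le z'$. The gradient bound now gives $u'(x)\le u(x)+C_Mr$. Exchanging $u$ and $u'$, we obtain $|u-u'|\le C_Mr$ on $\overline B{}^8_1$.

By Proposition 2.7 and Lemma 1.1, $\dim_B(\mathcal Y)\le\log_2N_1$. Since $\mathcal S_M\subset\mathcal Y+[-M,M]$, we can take $d_*=1+\log_2N_1$. ∎

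## 3. Corollaries

### 3.1. The topological dimension

**Corollary 3.1.** *With the topology of locally uniform convergence on $\mathbb R^8$, the set $\mathcal S$ has topological dimension at most $d_*$.*

*Proof.* We first check that this topology is the one induced by $C(\overline B{}^8_1)$. Suppose that $u_k,u\in\mathcal S$ and $u_k\to u$ uniformly on the unit ball. Let $F\in\mathcal G$ be any subsequential limit of the subgraphs of the $u_k$. The analytic function $z-u(x)$ vanishes on an open part of the connected analytic manifold $\operatorname{reg}\partial F$, and hence on all of it. So $F$ is the subgraph of $u$, and (M1) shows that $u_k\to u$ locally uniformly.

The sets $\mathcal S_M$, $M\in\mathbb N$, are closed in $\mathcal S$ and cover it. Each has topological dimension at most $\dim_B(\mathcal S_M)\le d_*$. The result follows from the countable sum theorem (Hurewicz & Wallman, 1941). ∎

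### 3.2. Finitely many determining measurements

**Corollary 3.2.** *For every integer $k>2d_*$ there are finite signed measures $m_1,\dots,m_k$ on $\overline B{}^8_1$ such that the map*
$$
u\mapsto\Big(\int u\,dm_1,\dots,\int u\,dm_k\Big)
$$
*is injective on $\mathcal S$.*

*Proof.* If a compact subset of a Banach space has box-counting dimension less than $k/2$, then a prevalent set of bounded linear maps into $\mathbb R^k$ is injective on it (Hunt & Kaloshin, 1999). Apply this to the closures of the increasing sets $\mathcal S_M$, $M\in\mathbb N$, in $C(\overline B{}^8_1)$. A countable intersection of prevalent sets is prevalent, and so is non-empty. ∎

## 4. Conclusion

We have bounded the dimension of the set of entire minimal graphs over $\mathbb R^8$ without classifying the minimising cones in $\mathbb R^8$. Apart from the quadratic ones, we have not needed to know whether these cones are integrable, strictly stable or strictly minimising. The constant $d_*$ comes from compactness arguments and is not explicit.

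The argument does not settle the case $n\ge9$. We used $n=8$ to know that the singular set of a limit consists of isolated lines, and to obtain the exponent $\beta<3$ in Proposition 2.4 for every non-quadratic cone.

## Appendix: Singular lines with a quadratic tangent cone

In this appendix we prove Lemma 2.3. Related non-concentration estimates, for the distance to a fixed model surface, are due to Székelyhidi (2020) and Edelen & Székelyhidi (2024).

Let $\mathbf C\subset\mathbb R^8$ be the tangent cone of $\Gamma$ at $p$, regarded as an open set. It satisfies $\mathbf C=-\mathbf C$, and $|\mathrm{II}|^2=6/|x|^2$ on its boundary. Minimising quadratic cones are strictly stable and strictly minimising. We use three known facts about them.

**(Q1)** (Hardt & Simon, 1985; see also Edelen & Spolaor, 2023.) There are minimisers $H_\lambda$, increasing in $\lambda\in\mathbb R$, whose boundaries partition $\mathbb R^8$, with $H_0=\mathbf C$ and $H_{t\lambda}=tH_\lambda$ for $t>0$. For $\lambda\ne0$ the boundary is smooth, and outside a compact set it is a normal graph over $\partial\mathbf C$ of height $(c_\pm+o(1))\lambda^3|x|^{-2}$, where $c_\pm>0$. The Jacobi field $|x\cdot\nu|$ is positive on it, and is comparable to $|x|^{-2}$ at infinity.

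**(Q2)** (Simon & Solomon, 1986; Edelen & Spolaor, 2023.) A minimiser in $\mathbb R^8$ that has $\mathbf C$ as a blow-down is of the form $a+H_\lambda$. A minimising cone sufficiently close to $\mathbf C$ is a rotation of $\mathbf C$.

**(Q3)** (Edelen & Székelyhidi, 2024.) Suppose that a complete embedded minimal hypersurface in $\mathbb R^9$ lies on one side of $\partial\mathbf C\times\mathbb R$, and that its density at infinity is less than twice that of the cone. Then it is $\partial H_\lambda\times\mathbb R$ for some $\lambda$.

Let $\mathcal K$ be the compact set of cylinders $(O\mathbf C)\times\mathbb R$ with $O\in O(8)$. Let $\mathcal Q$ consist of those $F\in\mathcal G$ that have a blow-down in $\mathcal K$. Below, $H_\lambda$ denotes the family in (Q1) for the relevant rotation of $\mathbf C$. Since singular members of $\mathcal G$ are cylinders, (Q2) shows that
$$
F\in\mathcal Q\ \text{ and }\ 0\in\operatorname{sing}\partial F\quad\Longrightarrow\quad F\in\mathcal K. \tag{9}
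$$

By a *blow-up at height $z_0$* we mean a subsequential limit of sets $(E_j-X_j)/s_j$, where $\partial E_j\ni X_j\to(p,z_0)$ and $s_j\to0$.

**Lemma A.1.** *Every blow-up is a half-space or belongs to $\mathcal Q$.*

*Proof.* Measure distances in $L^1(B_1)$. By (Q2) there is a $\delta>0$ such that every cone in $\mathcal G$ within distance $\delta$ of $\mathcal K$ belongs to $\mathcal K$.

Let $\delta_j(s)$ be the distance from $(E_j-X_j)/s$ to $\mathcal K$. Fix $\bar s>0$ so small that $(E-(p,z_0))/s$ is within $\delta/2$ of $\mathcal K$ for all $s\le\bar s$. For large $j$ put
$$
t_j=\inf\{t\in(0,\bar s]:\ \delta_j<\delta\text{ on }[t,\bar s]\}.
$$
Then $t_j\to0$. After passing to a subsequence, there are two cases.

If $t_j=O(s_j)$, then every blow-down of the blow-up is a cone within $\delta$ of $\mathcal K$. So the blow-up belongs to $\mathcal Q$.

If $s_j/t_j\to0$, let $F'$ be a limit of $(E_j-X_j)/t_j$. By the first case $F'\in\mathcal Q$. Its distance from $\mathcal K$ is exactly $\delta$, so it is regular at $0$, by (9). The blow-up at the smaller scale $s_j$ is therefore a half-space. ∎

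**Lemma A.2.** *After passing to a subsequence, there is at most one height at which some blow-up is neither a half-space nor a cylinder.*

*Proof.* For $F\in\mathcal G$ let $F^\pm=\lim_{t\to\infty}(F\pm te)$. These are cylinders, and $F^-\subset F\subset F^+$.

Suppose that $F\in\mathcal Q$ is not a cylinder. If $F^+\ne\mathbb R^9$, then one of its blow-downs contains a member of $\mathcal K$, and equals it by (M3). Hence $F^+=(a+H_\lambda)\times\mathbb R$, by (Q2). If $\lambda\le0$, then the smooth hypersurface $\partial F$ lies on one side of a translate of the conical cylinder, and (Q3) makes $F$ a cylinder. So $\lambda>0$. Arguing in the same way for $F^-$, we find that
$$
\begin{aligned}
F^+&=\mathbb R^9\quad\text{or}\quad(a+H_\lambda)\times\mathbb R\ \text{ for some }a\text{ and some }\lambda>0,\\
F^-&=\emptyset\quad\text{or}\quad(a+H_\lambda)\times\mathbb R\ \text{ for some }a\text{ and some }\lambda<0.
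\end{aligned}\tag{10}
$$

If a blow-up of this kind exists, pass to the subsequence that defines it. Suppose that a further subsequence gives another one at a different height. Denote the two sequences of centres and scales by $X_j=(x_j,z_j)$, $s_j$ and $X_j'=(x_j',z_j')$, $s_j'$, ordered so that $\lim z_j<\lim z_j'$. Put
$$
\sigma_j=\max\{s_j,\ s_j',\ |x_j-x_j'|\}\to0 .
$$
Along a subsequence, $(E_j-X_j)/\sigma_j\to V$, $(E_j-X_j')/\sigma_j\to V'$ and $(x_j'-x_j)/\sigma_j\to b$. We may also assume that $s_j/\sigma_j$ and $s_j'/\sigma_j$ converge.

If $s_j/\sigma_j$ has a positive limit, then $V$ is a dilate of the first blow-up, and satisfies (10). Otherwise $V$ is singular at $0$, because that blow-up is not a half-space, and so $V\in\mathcal K$ by Lemma A.1 and (9). The same alternatives hold for $V'$.

Since $(z_j'-z_j)/\sigma_j\to\infty$, the monotonicity of $E_j$ gives $V'+(b,0)+te\subset V-te$ for every $t>0$. Hence $(V')^++(b,0)\subset V^-$. This excludes the possibilities $\mathbb R^9$ and $\emptyset$, and by (M3) the two sides have the same blow-down. After a rotation, the inclusion gives
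$$
b+a'+\mathbf C\ \subset\ b+a'+H_{\lambda'}\ \subset\ a+H_\lambda\ \subset\ a+\mathbf C,\qquad\lambda\le0\le\lambda' .
$$

Because $\mathbf C=-\mathbf C$, an inclusion $q+\mathbf C\subset\mathbf C$ implies $q+\mathbf C=\mathbf C$, and hence $q=0$. So $b+a'=a$ and $\lambda=\lambda'=0$. By (10), both $s_j/\sigma_j$ and $s_j'/\sigma_j$ must tend to zero. Then $V,V'\in\mathcal K$, so that $a=a'=0$ and $b=0$. But in this case $|b|=1$, a contradiction. ∎

*Proof of Lemma 2.3.* Pass to the subsequence of Lemma A.2, which does not change $v$. Let $X_0\in\overline B_1$ be a point of the line that is not at the exceptional height. Choose $\rho\le\frac14$ so that $\overline B_\rho(X_0)$ avoids that height and all other singular lines.

On $\partial E_j\cap\overline B_\rho(X_0)$ define
$$
\tau_j=\max\{\ell_j,h_j\},\qquad\zeta(Y)=\rho-|Y-X_0|,\qquad\Phi_j=h_j\,\tau_j^{5/2}\zeta^N,
$$
with $N$ as in Lemma 2.2. For large $j$ we have $\tau_j\le1$ on this set. If $\max\Phi_j/g_j$ is bounded along a subsequence, then $v\ell^{5/2}$ is bounded in $B_{\rho/2}(X_0)$, as required.

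Suppose instead that $\Phi_j(Y_j)/g_j\to\infty$, where $Y_j$ maximises $\Phi_j$. Lemma 2.2 gives $\Phi_j/g_j\le C(\zeta/\tau_j)^N$ at $Y_j$. So $s_j:=\tau_j(Y_j)$ satisfies $\zeta(Y_j)/s_j\to\infty$. In particular $s_j\to0$, and a subsequence of $Y_j$ converges to a point of the line that is not at the exceptional height.

Translate $Y_j$ to the origin and dilate by $1/s_j$, keeping the same notation. Then $\tau_j(0)=1$, and
$$
h_j\,\ell_j^{5/2}\le(1+o(1))\,h_j(0)\qquad\text{on bounded subsets of }\partial E_j. \tag{11}
$$
A subsequential limit $F$ of the rescaled sets $E_j$ has $\ell_F(0)\le1$, so it is not a half-space. By Lemmas A.1 and A.2 and (Q2), we may choose horizontal coordinates in which $F=H_\lambda\times\mathbb R$. On $\partial F$ we have $\ell\ge c|x|$. After passing to a further subsequence, there are two cases.

*Case 1: $h_j(0)$ has a positive limit.* The sets $G_j$ subconverge to a minimiser $G\supsetneq F$ in $\mathbb R^9$. By (11), the pair $(F,G)$ satisfies $h\le C|x|^{-5/2}$ on $\partial F$.

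By (M3), any limit of rescalings of $G$, about points of the axis and with scales tending to infinity, equals $\mathbf C\times\mathbb R$. So for large $|x|$, uniformly in $z$, the set $G$ is bounded by a single normal graph over $\partial F$ of height $O(|x|^{-5/2})$. By (Q1), for each $\lambda'>\lambda$ there is therefore an $R_{\lambda'}$ such that
$$
G\cap\{|x|>R_{\lambda'}\}\subset H_{\lambda'}\times\mathbb R. \tag{12}
$$

Let $\lambda_*$ be the least parameter for which $G\subset H_{\lambda_*}\times\mathbb R$. It is finite by (12), and $\lambda_*>\lambda$. Fix $\lambda'\in(\lambda,\lambda_*)$. By (12) there are points of $G$ with $|x|\le R_{\lambda'}$ that approach $\partial H_{\lambda_*}\times\mathbb R$. Translating vertically and passing to a limit gives a minimiser $G'\subset H_{\lambda_*}\times\mathbb R$ whose boundary meets $\partial H_{\lambda_*}\times\mathbb R$. By (M3) these two sets are equal. But $G'$ also satisfies (12), which is a contradiction.

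*Case 2: $h_j(0)\to0$.* Now $\ell_j(0)=1$ for large $j$. Applying Lemma 2.1 on larger and larger balls, we find that $h_j/h_j(0)$ subconverges to a positive Jacobi field $w$ on $\operatorname{reg}\partial F$. By (11), $w\le C|x|^{-5/2}$.

Suppose that $\lambda\ne0$. By (Q1), the ratio $w/|x\cdot\nu|$ is bounded, and tends to zero as $|x|\to\infty$ uniformly in $z$. After translating vertically and passing to a limit, we may assume that it attains its positive supremum. The strong maximum principle then makes it constant, which is impossible.

Suppose that $\lambda=0$, and let $m=\sup|x|^{5/2}w\in(0,\infty)$. After translating vertically, dilating and passing to a limit, we may assume that $m$ is attained. The function $w-m|x|^{-5/2}$ then has a maximum equal to zero, at which $L(w-m|x|^{-5/2})\le0$. On the other hand, $L|x|^\gamma=(\gamma^2+5\gamma+6)|x|^{\gamma-2}$, so
$$
L\big(w-m|x|^{-5/2}\big)=\tfrac m4\,|x|^{-9/2}>0 .
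$$
This contradiction completes the proof. ∎
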